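\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{hyp}{Hypothesis}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qb}{\bar{\Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Rb}{\bar{\cR}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sM}{\mathsf{M}}
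\newcommand{\sS}{\mathsf{S}}
\newcommand{\ang}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ver}{Ver}
\DeclareMathOperator{\dlog}{dlog}

\title{An Explicit Reciprocity Law for the\\ Stark Units of a Real Quadratic Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be any finite abelian extension of a real quadratic field $k$, and $p$ any odd prime. We prove the analogues of Solomon's Integrality and Congruence Conjectures for the characters of $K/k$ of mixed signature. Thus the Hilbert symbols of the Stark element at one real place of $k$ are given by a $p$-adic regulator, determined by the $L$-values at $s=1$ of the opposite signature. This is a reciprocity law of Artin--Hasse type for real quadratic Stark units, and it yields a $p$-adic functional equation for them. The only assumption is that the Stark elements over $k$ are rational, a case of Stark's conjecture for which Radchenko and Wheeler have announced a proof. We show that their finite quantum dilogarithm is a unit on a self-dual finite flat group scheme, and then differentiate its pentagon relation.
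\end{abstract}

\section{Introduction}

Let $k$ be a real quadratic field and $K$ a finite abelian extension of $k$ with group $G$. Let $S$ be a finite set of places of $k$ containing the infinite places and those ramified in $K$. The equivariant $L$-function of these data is the meromorphic continuation of
\[
\Theta_{K,S}(s)=\prod_{\fq\notin S}\bigl(1-N\fq^{-s}\sigma_\fq^{-1}\bigr)^{-1}\in\C G .
\]
A character of $G$ has a sign at each real place of $k$, and twisting by the cyclotomic character reverses both signs. So the four signatures fall into two pairs. One pair consists of the totally even and totally odd signatures, the other of the two mixed ones.

The first pair is the subject of two conjectures of Solomon \cite{So}, made for any totally real base field and any odd prime $p$. He combines the totally odd part of $\Theta_{K,S}(1)$ with a $p$-adic regulator to obtain a map on semilocal units. The Integrality Conjecture says that this map takes values in $\Z_pG$. The Congruence Conjecture says that, when $K\supset\mu_{p^n}$, it computes the Hilbert symbols of the Rubin--Stark element, which comes from the totally even part of $\Theta_{K,S}$ at $s=0$. Over $\Q$, Solomon deduced both from the reciprocity law of Artin--Hasse \cite{AH} and Coleman \cite{Co2} for the numbers $1-\zeta$. Base change then gave them for absolutely abelian $K$, under a mild condition.

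Burns, Kurihara and Sano \cite{BKS} later placed the Congruence Conjecture in a family of conjectural congruences between Stark elements, for any base field and any signature. The evidence is discussed there and in \cite{BBS}. As far as we know, the reciprocity laws proved so far for whole families of Stark units all rest on cyclotomic or elliptic units. Such units are values of an algebraic function at torsion points of an algebraic group, and the law is found by differentiating that function (see \cite{Wi,dS}). No such group is available over a real quadratic field.

This paper proves both of Solomon's statements for the second pair of signatures. The part of $\Theta'_{K,S}(0)$ of one mixed signature defines a Stark element $\eta_{K,S}$. The part of $\Theta_{K,S}(1)$ of the other defines a map $\fs_{K,S}$ on semilocal units. Theorem~\ref{thm:main} says that $\fs_{K,S}$ is integral and gives the explicit reciprocity law for $\eta_{K,S}$. There is no condition on $|G|$, on the ramification of $K/k$, or on the decomposition of the odd prime $p$ in $k$.

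Like the Congruence Conjecture, the theorem presupposes that the Stark elements come from actual units. We assume this for all abelian extensions of $k$ (Hypothesis~\ref{hyp:stark}). Radchenko and Wheeler \cite{RW} have proved that the real numbers concerned are algebraic. They have since announced an AI-generated proof of the unit property and the Galois action, and hence of our hypothesis (see \cite[\S1, footnote~1]{Zh}). We have not verified that proof, so we keep the hypothesis explicit. Nothing is proved here about the first pair of signatures, where the Stark conjecture has rank two and is still open.

The proof starts from the main discovery of \cite{RW}: suitable square roots of the Stark units satisfy a pentagon relation on a finite abelian group $A$. We make $A$ into a self-dual finite flat group scheme over a $p$-adic ring and show that these square roots are the values of a single unit on it (Theorem~\ref{thm:unit}). Modulo a high power of $p$ this scheme has a tangent vector, along which the pentagon relation can be differentiated. The result is that the logarithmic derivative of the unit is essentially minus its own Fourier transform. Sen's formula for the Hilbert symbol converts this into the reciprocity law. The model for this argument is the way in which the symmetry of the Kronecker theta function underlies the functional equation of Katz's $p$-adic $L$-function \cite{Ka,BK}.

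Section~\ref{sec:objects} contains the definitions and Section~\ref{sec:statements} the statements. In Section~\ref{sec:beta} we rewrite $\fs_{K,S}$ as a trace. Section~\ref{sec:dilog} recalls the finite quantum dilogarithm and determines the exact Galois action on it. Sections~\ref{sec:scheme} and~\ref{sec:diff} carry out the interpolation and the differentiation, and Section~\ref{sec:proofs} completes the proofs.

We use the following notations. Number fields are subfields of $\Qb\subset\C$. The discriminant of $k$ is $d_k$, we take $\sqrt{d_k}>0$, and $x'$ is the conjugate of $x\in k$. We put $\ee(x)=\exp(2\pi ix)$ and $\zeta_n=\ee(1/p^n)$. The $p$-adic cyclotomic character is $\kappa$. Reciprocity maps send uniformisers to arithmetic Frobenius elements. The involution $g\mapsto g^{-1}$ of a group ring is written $x\mapsto x^*$. We put $K_p=K\otimes\Q_p$ and write $U^1(K_p)$ for its group of principal units. For a non-zero ideal $\ff$ of $\cO_k$, the narrow ray class field is $K_\ff$ and the set of places dividing $\ff\infty$ is $S_\ff$. The totally positive units congruent to $1$ modulo $\ff$ are generated by $\eps_\ff>1$.

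\section{The Objects Involved}\label{sec:objects}

\subsection{The Elements $\eta_{K,S}$ and $\xi_{K,S}$}

Fix $\tau_1,\tau_2\in\Gal(\Qb/\Q)$ with distinct restrictions to $k$, in either order. Let $c$ be complex conjugation and put $c_i=\tau_i^{-1}c\tau_i$. The two mixed signatures correspond to the idempotents
\[
e_1=\tfrac14(1+c_1)(1-c_2),\qquad e_2=\tfrac14(1-c_1)(1+c_2)
\]
of $\Z[\frac12]G$. Each function $e_i\Theta_{K,S}(s)$ is entire and vanishes at $s=0$. Define $\C G$-linear maps
\[
\lambda_i:\C\otimes\cO_K^\times\to\C G,\qquad a\otimes x\mapsto a\sum_{g\in G}\log|\tau_igx|\,g^{-1}.
\]
By Dirichlet's theorem, $\lambda_i$ maps $e_i(\C\otimes\cO_K^\times)$ isomorphically onto $e_i\C G$.

\begin{defn}
The elements $\eta_{K,S}\in e_1(\C\otimes\cO_K^\times)$ and $\xi_{K,S}\in e_2(\C\otimes\cO_K^\times)$ are determined by
\[
\lambda_1(\eta_{K,S})=e_1\Theta'_{K,S}(0),\qquad \lambda_2(\xi_{K,S})=\frac{i}{2\pi}\bigl(e_2\Theta_{K,S}\bigr)(1)^* .
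\]
\end{defn}

If $L\supset K$ is abelian over $k$ and unramified outside $S$, restriction of automorphisms sends $\Theta_{L,S}$ to $\Theta_{K,S}$. Hence
\begin{equation}\label{eq:norms}
N_{L/K}\eta_{L,S}=\eta_{K,S},\qquad N_{L/K}\xi_{L,S}=\xi_{K,S}.
\end{equation}
We assume the following from now on. It is Stark's conjecture in the form \cite[Conj.~I.5.1]{Ta2}, for the characters of mixed signature over $k$.

\begin{hyp}\label{hyp:stark}
For all $K$ and $S$ as above, $\eta_{K,S}$ lies in $\Q\otimes\cO_K^\times$.
\end{hyp}

The next statement is needed for the remaining definitions. Its two parts will be proved in Sections~\ref{sec:beta} and~\ref{sec:dilog} respectively.

\begin{prop}\label{prop:basic}
\textup{(i)} $\xi_{K,S}$ lies in $\Qb\otimes\cO_K^\times$.

\textup{(ii)} $4\eta_{K,S}=1\otimes x_{K,S}$ for a unit $x_{K,S}$ of $K$ fixed by $c_1$.
\end{prop}

The unit $x_{K,S}$ is clearly unique up to sign.

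\subsection{Hilbert Symbols and the Pairing $H_{K,n}$}

Let $p$ be odd and suppose that $K\supset\mu_{p^n}$. For a completion $F$ of $K$ at a finite place and $x,y\in F^\times$, define $[x,y]_{F,n}\in\Z/p^n\Z$ by
\[
(y^{1/p^n})^{\sigma_x-1}=\zeta_n^{[x,y]_{F,n}},
\]
where $\sigma_x$ is the local Artin symbol. This is the convention of \cite{So}. Summing over the places above $p$ gives a skew-symmetric pairing $[\,\cdot\,,\cdot\,]_{K,n}$ on $K_p^\times$. It satisfies
\begin{equation}\label{eq:equiv}
[\sigma x,\sigma y]_{\sigma K,n}=\kappa(\sigma)[x,y]_{K,n}\qquad(\sigma\in\Gal(\Qb/\Q)).
\end{equation}
If $L\supset K(\mu_{p^l})$ with $l\ge n$, then also
\begin{equation}\label{eq:proj}
[x,y]_{L,l}\equiv[N_{L/K}x,y]_{K,n}\pmod{p^n}\qquad(x\in L_p^\times,\ y\in K_p^\times).
\end{equation}
For $u\in U^1(K_p)$ we put $[\eta_{K,S},u]_{K,n}=\frac14[x_{K,S},u]_{K,n}$ and
\[
H_{K,n}(\eta_{K,S},u)=\sum_{g\in G}[\eta_{K,S},gu]_{K,n}\,g^{-1}\in(\Z/p^n\Z)G .
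\]

\subsection{The Map $\fs_{K,S}$}

Fix an embedding $j:\Qb\to\Qb_p$. For a unit $u$ of $\cO_K\otimes\Z_p$ put
\[
\lambda_{i,p}(u)=\sum_{g\in G}\log_p(j\tau_igu)\,g^{-1}\in\Qb_pG .
\]
On $\Qb\otimes\cO_K^\times$ we define $\lambda_{i,p}(a\otimes x)=j(a)\lambda_{i,p}(x)$.

\begin{defn}
For $u\in U^1(K_p)$ we set
\[
\fs_{K,S}(u)=\lambda_{1,p}(u)\lambda_{2,p}(\xi_{K,S})-\lambda_{2,p}(u)\lambda_{1,p}(\xi_{K,S})\in e_2\Qb_pG .
\]
\end{defn}

This is Solomon's $p$-adic regulator, evaluated at $u\wedge\xi_{K,S}$. For totally odd characters, $L(1,\chi)$ is an algebraic multiple of $\pi^2$ and both arguments of the regulator remain free. In mixed signature $L(1,\chi)/\pi$ is the logarithm of an element of $\Qb\otimes\cO_K^\times$, and that element occupies one of the arguments.

\section{Statements of the Results}\label{sec:statements}

In all the statements $p$ is an odd prime and Hypothesis~\ref{hyp:stark} is in force.

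\begin{thm}\label{thm:main}
Let $K/k$ be any finite abelian extension, and suppose that $S$ also contains the places above $p$.
\begin{enumerate}
\item[\textup{(i)}] \textup{(Integrality.)} The map $\fs_{K,S}$ is independent of $j$ and takes values in $\Z_pG$.
\item[\textup{(ii)}] \textup{(Congruence.)} If $K\supset\mu_{p^n}$, then for every $u\in U^1(K_p)$
\[
\fs_{K,S}(u)\equiv\kappa(\tau_1)\,H_{K,n}(\eta_{K,S},u)\pmod{p^n}.
\]
\end{enumerate}
\end{thm}

\begin{rem}
The isomorphism $\tau_1:K\to\tau_1K$ carries $\eta$, $\xi$ and $\fs$ to the corresponding objects for the data $(\tau_1K,\tau_1S,1,\tau_2\tau_1^{-1})$. By \eqref{eq:equiv} it multiplies Hilbert symbols by $\kappa(\tau_1)$. So there is no loss in assuming, \emph{as we do from now on, that $\tau_1=1$}.
\end{rem}

For ray class fields the law can be written out in full. Let $\Lambda$ be a fractional ideal of $k$ and $\eps>1$ a totally positive unit. For $y\in(\eps-1)^{-1}\Lambda/\Lambda$ define the \emph{Stark number}
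\begin{equation}\label{eq:X}
X_\Lambda(y)=\exp\left(\frac{d}{ds}\bigg|_{s=0}\ \sum_{0\ne\alpha\in(y+\Lambda)/\eps^{\Z}}\frac{\sgn(\alpha')}{|N\alpha|^{s}}\right),
\end{equation}
the series being continued analytically. It is an algebraic unit by Hypothesis~\ref{hyp:stark} (see Lemma~\ref{lem:St}).

\begin{thm}\label{thm:explicit}
Let $p^n$ divide $\ff$, with $n\geq1$. Take $\eps=\eps_\ff$ and put $\nu=\eps-1$ and $\Delta=\sqrt{d_k}\,N\ff$. Embed $\Qb$ in $\Qb_p$ in any way, and let $F$ be the closure of $K_\ff$. Then $X_\ff(1)$ lies in $K_\ff$, the number
\[
\Sigma=\frac1\Delta\sum_{y\in\nu^{-1}\ff/\ff}\ee\Bigl(\Tr_{k/\Q}\frac{\nu y}{\Delta}\Bigr)\log_pX_\ff(y)
\]
lies in $F$, and for every principal unit $u$ of $F$
\[
[X_\ff(1),u]_{F,n}\equiv\Tr_{F/\Q_p}(\Sigma\log_pu)\pmod{p^n}.
\]
\end{thm}

In the cyclotomic law for $1-\ee(1/f)$, the place of $\Sigma$ is taken by $f^{-1}\ee(1/f)/(\ee(1/f)-1)$, which is a finite Fourier transform of values of the first Bernoulli polynomial. Here those values are replaced by $p$-adic logarithms of Stark units.

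We give two consequences in the cyclotomic tower. Let $K$ and $S$ be as in Theorem~\ref{thm:main}. Put $K_n=K(\mu_{p^n})$ and $G_\infty=\Gal(K(\mu_{p^\infty})/k)$. For a norm-coherent sequence $u=(u_n)$ with $u_n\in U^1(K_{n,p})$, define $\psi(u)\in K_p$ in Iwasawa's manner by
\[
\Tr_{K_p/\Q_p}(\psi(u)\log_px)=\lim_n\,[x,u_n]_{K_n,n}\qquad\text{for all }x\in U^1(K_p).
\]

\begin{cor}[$p$-adic functional equation]\label{cor:fe}
The elements $\fs_{K_n,S}(u_n)$ form a measure $\mathcal L_u\in\Z_p[[G_\infty]]$. The homomorphism $\Z_p[[G_\infty]]\to\Z_pG$ given by $g\mapsto\kappa(g)\,g^{-1}|_K$ sends it to
\[
\sum_{g\in G}\Tr_{K_p/\Q_p}\bigl(\psi(u)\log_p(g^{-1}\eta_{K,S})\bigr)\,g .
\]
\end{cor}

So a measure defined by the $L$-values at $s=1$ gives, after one cyclotomic twist, the $p$-adic logarithms of the Stark elements at $s=0$.

Next, let $\tilde K$ be the compositum of the $\Z_p$-extensions of $K$, and $\tilde K_2/K$ the subextension with group $e_2\Gal(\tilde K/K)$.

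\begin{cor}\label{cor:zp}
The map $\fs_{K,S}$ induces an isomorphism $\Q\otimes\Gal(\tilde K_2/K)\cong e_2\Q_pG$. The field $\tilde K_2$ lies in the extension of $K(\mu_{p^\infty})$ generated by the $p^n$th roots of the conjugates over $k$ of the units $x_{K_n,S}$, for $n\ge1$.
\end{cor}

\section{The Map $\fs_{K,S}$ as a Trace}\label{sec:beta}

Let $\A$ be the ring of finite ad\`eles of $k$. For $r\in\A^\times$ we write $|r|$ for its module and $\sigma_r\in\Gal(k^{\rm ab}/k)$ for its Artin symbol. Every element of that group has this form. A \emph{test function} is a locally constant function $\phi$ on $\A$ of compact support. We put $\phi_r(x)=\phi(rx)$ and $\phi'(x)=\phi(x')$, and write $\one_{y+\Lambda}$ for the characteristic function of the closure of $y+\Lambda$.

If $\phi_\eps=\phi$ for a totally positive unit $\eps>1$, define
\[
Z_\eps(s,\phi)=\sum_{\alpha\in k^\times/\eps^\Z}\phi(\alpha)\sgn(\alpha')\,|N\alpha|^{-s}.
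\]
This is entire and vanishes at $s=0$. Clearly $Z_{\eps^m}=mZ_\eps$, and $Z'_\eps(0,\phi_\alpha)=\sgn(\alpha')Z'_\eps(0,\phi)$ for $\alpha\in k^\times$.

Let $\fF\phi(z)=\int_\A\phi(x)\ee(\Tr xz)\,dx$. Here $\hat\cO_k$ has volume $d_k^{-1/2}$, and $\ee$ is evaluated by means of $(\Q\otimes\hat\Z)/\hat\Z=\Q/\Z$. Hecke's functional equation reads
\[
Z_\eps(s,\phi)=-2i(2\pi)^{2s-2}\,\Gamma(1-s)^2\sin(\pi s)\,Z_\eps(1-s,\fF\phi).
\]
The factor comes from the transforms of $|x|^{-s}$ and $\sgn(x)|x|^{-s}$ on $\mathbb R$ against $\ee(-xz)$. These are $2\Gamma(1-s)|2\pi z|^{s-1}$ multiplied by $\sin\frac{\pi s}2$ and by $-i\sgn(z)\cos\frac{\pi s}{2}$ respectively. Letting $s\to1$ gives
\begin{equation}\label{eq:fe}
\frac{i}{2\pi}Z_\eps(1,\phi)=Z'_\eps(0,\fF\phi).
\end{equation}

Take $\phi=\one_{1+\ff}$, $\eps=\eps_\ff$ and $\Theta=\Theta_{K_\ff,S_\ff}$. To each $\alpha$ with $\phi(r\alpha)=1$ associate the ideal generated by $r\alpha$. Sorting the $\alpha$ by their signs, we find that
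\begin{equation}\label{eq:coeff}
\begin{aligned}
|r|^sZ_\eps(s,\phi_r)&\ \text{ is the coefficient of $\sigma_r^{-1}$ in }4e_1\Theta(s),\\
|r|^sZ_\eps(s,(\phi_r)')&\ \text{ is the coefficient of $\sigma_r^{-1}$ in }4e_2\Theta(s).
\end{aligned}
\end{equation}

Let $\mathcal U$ be the group of units of $k^{\rm ab}$. Define $\ell:\C\otimes\mathcal U\to\C$ by $\ell(a\otimes x)=a\log|x|$, and $\ell_j:\Qb\otimes\mathcal U\to\Qb_p$ by $\ell_j(a\otimes x)=j(a)\log_pj(x)$.

\begin{lemma}\label{lem:St}
For each $\Q$-valued test function $\phi$ fixed by $\eps$ there is a unique $\St_\eps(\phi)\in\Q\otimes\mathcal U$, fixed by $c_1$, with $\ell(\St_\eps(\phi))=Z'_\eps(0,\phi)$. It is negated by $c_2$, and $\sigma_r\St_\eps(\phi)=\St_\eps(\phi_r)$.
\end{lemma}

\begin{proof}
Uniqueness holds because $\pm1$ are the only real numbers of absolute value $1$. By \eqref{eq:coeff} and Hypothesis~\ref{hyp:stark} we may take
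\[
\St_{\eps_\ff}((\one_{1+\ff})_r)=4\sigma_r\eta_{K_\ff,S_\ff}.
\]
Every $\one_{y+\Lambda}$ is of the form $(\one_{1+\ff})_r$: choose an id\`ele $r^{-1}$ in the closure of $y+\Lambda$ which generates $y\cO_k+\Lambda$, and put $\ff=r\Lambda$. The general case follows by linearity, after replacing $\eps$ by a power.
\end{proof}

We extend $\St_\eps$ linearly to $\Qb$-valued test functions. Put
\[
b_{K,S}=(1\otimes\tau_2)\,\xi_{K,S}.
\]
Let $\Ver:\Gal(\Qb/\Q)\to\Gal(k^{\rm ab}/k)$ be the transfer, and put $\chi_k(\sigma)=\sigma(\sqrt{d_k})/\sqrt{d_k}$.

\begin{lemma}\label{lem:b}
\textup{(i)} With $\phi=\one_{1+\ff}$ and $\eps=\eps_\ff$ we have $4b_{K_\ff,S_\ff}=\St_\eps(\fF\phi')$. In the notation of Theorem~\ref{thm:explicit},
\begin{equation}\label{eq:bexplicit}
4b_{K_\ff,S_\ff}=\sum_{y\in\nu^{-1}\ff/\ff}\Delta^{-1}\ee\bigl(\Tr(\nu y/\Delta)\bigr)\otimes X_\ff(y).
\end{equation}

\textup{(ii)} For all $K$ and $S$, the element $\xi=\xi_{K,S}$ lies in $\Qb\otimes\cO_K^\times$, and
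\[
(\sigma\otimes1)\xi=\chi_k(\sigma)\,(1\otimes\Ver(\sigma)^{-1})\xi\qquad(\sigma\in\Gal(\Qb/\Q)).
\]
\end{lemma}

\begin{proof}
(i) Both sides of the first equation are fixed by $1\otimes c_1$ and negated by $1\otimes c_2$. By the injectivity of $\lambda_1$ it suffices to compare their images under $\ell\circ(1\otimes\sigma_{r'})$ for all $r$. Since $\sigma_{r'}\tau_2=\tau_2\sigma_r$, the left side gives $i/2\pi$ times the coefficient of $\sigma_r$ in $4e_2\Theta(1)$. By \eqref{eq:coeff} and \eqref{eq:fe} this is
\[
\frac{i}{2\pi}|r|^{-1}Z_\eps\bigl(1,(\phi_{1/r})'\bigr)=Z'_\eps\bigl(0,(\fF\phi')_{r'}\bigr),
\]
which is what the right side gives.

Now $\fF\phi'(z)=\Delta^{-1}\ee(\Tr z)\one_{\Delta^{-1}\ff}(z)$. Substitute $z=\nu y/\Delta$. The conjugate of $\nu/\Delta$ is $\nu/(\eps\Delta)$, which is positive, so the substitution does not change $\St_\eps$. This gives \eqref{eq:bexplicit}.

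(ii) By \eqref{eq:norms} we may assume $(K,S)=(K_\ff,S_\ff)$, and then algebraicity follows from (i). Suppose that $\sigma$ acts on the roots of unity by $r\in\hat\Z^\times$. Then $\sigma\circ\fF\phi'=\chi_k(\sigma)(\fF\phi')_r$, and $\sigma_r=\Ver(\sigma)^{-1}$ by class field theory. Lemma~\ref{lem:St} gives the formula with $b_{K,S}$ in place of $\xi$. This suffices, because $\Ver(\sigma)$ commutes with $\tau_2$ on $k^{\rm ab}$.
\end{proof}

This proves Proposition~\ref{prop:basic}(i).

\begin{prop}\label{prop:beta}
There is a unique $\beta_{K,S}\in K_p$ with $j(\beta_{K,S})=\ell_j(b_{K,S})$ for every embedding $j$. For $L/K$ as in \eqref{eq:norms} we have $\Tr_{L/K}\beta_{L,S}=\beta_{K,S}$. Moreover
\[
\fs_{K,S}(u)=\sum_{g\in G}\Tr_{K_p/\Q_p}\bigl(\beta_{K,S}\log_p(gu)\bigr)\,g^{-1}.
\]
\end{prop}

\begin{proof}
Let $\Gal(\Qb/\Q)$ act diagonally on $\Qb\otimes\mathcal U$, so that $\ell_{j\sigma}=\ell_j\circ\sigma$. We have $\Ver(\tau_2)=\tau_2^2$, and $\Ver(h)=\tau_2^{-1}h\tau_2\cdot h$ for $h\in\Gal(\Qb/k)$. Dropping subscripts, Lemma~\ref{lem:b}(ii) therefore gives
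\begin{equation}\label{eq:conj}
hb=(1\otimes\tau_2h^{-1})\xi,\qquad \tau_2hb=-(1\otimes h^{-1})\xi .
\end{equation}
In particular $\Gal(\Qb/K)$ fixes $b$. So $\ell_j(b)$ depends only on $j|_K$, and it does so $\Gal(\Qb_p/\Q_p)$-equivariantly. This gives $\beta$. The trace relation follows from \eqref{eq:norms} and the first equation of \eqref{eq:conj}.

Finally, the right side of the last assertion equals
\[
\sum_{i=1}^2\lambda_{i,p}(u)\sum_{h\in G}\ell_j(\tau_ihb)\,h .
\]
By \eqref{eq:conj} the inner sum is $\lambda_{2,p}(\xi)$ for $i=1$ and $-\lambda_{1,p}(\xi)$ for $i=2$.
\end{proof}

\section{The Finite Quantum Dilogarithm}\label{sec:dilog}

\subsection{The Results of Radchenko--Wheeler and Kopp}

Fix a totally positive unit $\eps>1$ and put $\nu=\eps-1$, so that $\nu'=-\nu/\eps$. For a fractional ideal $\Lambda$, the group $A=A_\Lambda=\nu^{-1}\Lambda/\Lambda$ has order $N=\nu^2/\eps$. Put
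\[
\omega_\Lambda(x,y)=\frac{xy'-x'y}{\sqrt{d_k}\,N\Lambda},\qquad
\ang{x,y}=\ee\bigl(\omega_\Lambda(x,\nu y)\bigr),\qquad
Q(x)=\pm\,\ee\bigl(\tfrac12\omega_\Lambda(x,\nu x)\bigr),
\]
where $N\Lambda$ is the ideal norm and the sign is $+$ exactly when $\nu x\in2\Lambda$. Then $\ang{\cdot,\cdot}$ is a perfect symmetric pairing on $A$. The function $Q$ on $A$ is even, and $Q(x+y)=Q(x)Q(y)\ang{x,y}$. We normalise the Fourier transform on $A$ by
\[
\hat f(v)=\frac1\nu\sum_{x\in A}f(x)\ang{x,v}.
\]
Applying it twice sends $f(x)$ to $\eps^{-1}f(-x)$.

Choose a basis $w_1,w_2$ of $\Lambda$ with $\omega_\Lambda(w_1,w_2)=1$ and $w_2$ totally positive. Define $\gamma\in{\rm SL}_2(\Z)$ by $\gamma\binom{w_1}{w_2}=\eps\binom{w_1}{w_2}$. It fixes $w_1/w_2$ and has positive lower left entry. Represent $x\in A$ by $x_1w_1+x_2w_2$ with $0<x_1\le1$, and for ${\rm Im}(z)>0$ put
\[
P_x(z)=\prod_{m\ge0}\bigl(1-\ee((m+x_1)z+x_2)\bigr).
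\]
The quotient $P_x(\gamma z)/P_x(z)$ continues analytically to $z=w_1/w_2$, where it takes a non-zero value $\Psi_\Lambda(x)$. This is independent of the basis, by the cocycle relation for the modular quantum dilogarithm (see \cite[\S2.2]{RW} and \cite{Ko}). The transformation law of Dedekind's eta function shows that $\Psi_\Lambda(0)/\sqrt\eps$ is a root of unity. We define
\[
E(x)=E_\Lambda(x)=\Psi_\Lambda(x)/\Psi_\Lambda(0),\qquad E^\vee=E^{-1}+\nu\one_{0},
\]
where $\one_0$ is the characteristic function of $0\in A$. Thus $E(0)=1$ and $E^\vee(0)=\eps$.

We use the following identities, which do not depend on Hypothesis~\ref{hyp:stark}:
\begin{align}
E^\vee(x)&=\eps\,Q(x)^{-1}E(-x),\label{eq:refl}\\
\widehat{E^\vee}&=\Psi_\Lambda(0)\,E,\label{eq:four}\\
\frac1\nu\sum_{x\in A}E(x+y)E^\vee(x)\ang{x,v}&=E(y)E(v)E^\vee(y+v)\qquad\text{for }(y,v)\ne(0,0),\label{eq:pent}\\
E(x)/E(-x)&=\pm X_\Lambda(x).\label{eq:limit}
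\end{align}
The first three are \cite[Theorem~2]{RW}, and \eqref{eq:pent} is the \emph{pentagon relation}. To pass to the notation used there, define $u\in\Z^2$ by $u_1w_1+u_2w_2=-\nu x$. Then
\[
E(x)=\frac{1}{\sqrt\eps\,F^-_\gamma(u)},\qquad E^\vee(x)=\sqrt\eps\,F_\gamma^+(u),\qquad Q(x)=\ang{u}_\gamma,\qquad \nu=\sqrt{\eps N}.
\]
Equation \eqref{eq:limit} follows from Kopp's refinement \cite[Theorem~1.1]{Ko} of Shintani's limit formula \cite{Sh}. For $x\ne0$ this expresses $\Psi_\Lambda(x)^2$ as $X_\Lambda(x)$ times a root of unity which is the same for $x$ and $-x$. (It is stated for the least admissible $\eps$. Replacing $\eps$ by a power raises both $\Psi_\Lambda(x)$ and $X_\Lambda(x)$ to that power.)

We also need a distribution relation.

\begin{lemma}\label{lem:dist}
Let $\fp$ be a prime of $k$ dividing $\nu$. For $x\in A_\Lambda$,
\[
\prod_{t\in\fp^{-1}\Lambda/\Lambda}E_\Lambda(x+t)=\mu\,E_{\fp^{-1}\Lambda}(x),\qquad\text{where }\ \mu=\prod_{t\in\fp^{-1}\Lambda/\Lambda}E_\Lambda(t).
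\]
\end{lemma}

\begin{proof}
Let $\fp$ lie above $p$. We can choose the basis so that $w_1/d,\,w_2/p$ is a basis of $\fp^{-1}\Lambda$, where $d=N\fp/p$. (If $d=1$, take for $w_2/p$ a totally positive primitive vector of $\fp^{-1}\Lambda$ outside $\Lambda$.) The product of the $P_{x+t}(z)$ is then the function $P_x$ for this new basis, evaluated at $pz/d$. Hence $\prod_t\Psi_\Lambda(x+t)=\Psi_{\fp^{-1}\Lambda}(x)$. Divide by the case $x=0$.
\end{proof}

\subsection{The Galois Action}

Hypothesis~\ref{hyp:stark} determines the conjugates of $E(x)$ only up to roots of unity. That is not enough for an additive identity such as \eqref{eq:pent}. The next lemma removes the ambiguity. (For other rigidity statements about these equations see \cite{RW,Ch}. Conditional formulae for the Galois action are also given in \cite{Di}.)

\begin{lemma}\label{lem:rigid}
Let $E_1,E_2:A\to\C^\times$ both satisfy $E_i(0)=1$, \eqref{eq:refl} and \eqref{eq:pent}, with $E_i^\vee=E_i^{-1}+\nu\one_0$. If $|E_1|=|E_2|$, then $E_1=E_2$.
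\end{lemma}

\begin{proof}
Put $\theta=E_1/E_2$. Then $\theta(0)=1$, and $\theta(-x)=\overline{\theta(x)}$ by \eqref{eq:refl}. Fix $y\ne0$ and let
\[
f_1(x)=E_1(x+y)E_1^\vee(x),\qquad f_2(x)=E_2(x)E_2^\vee(x+y).
\]
Equation \eqref{eq:pent} gives $\hat f_1$. Applied at $(-y,-v)$ and combined with \eqref{eq:refl}, it also gives
\[
\hat f_2(-v)=\ang{y,v}E_2(-y)E_2(-v)E_2^\vee(-y-v)=\eps^{-1}E_2^\vee(y)E_2^\vee(v)E_2(y+v).
\]
Now $E_1E_2^\vee=\theta+\nu\one_0$ and $E_1^\vee E_2=\bar\theta+\nu\one_0$. Put $J(y)=\sum_x\theta(x+y)\overline{\theta(x)}$. Parseval's identity $\sum_xf_1(x)f_2(x)=\eps\sum_v\hat f_1(v)\hat f_2(-v)$ becomes
\[
J(y)+2\nu\theta(y)=\theta(y)\overline{J(y)}+2\nu .
\]
This equation also holds for $y=0$.

Write $\theta=\sum_\chi a_\chi\chi$, summed over the characters of $A$, and let $a$ be the coefficient of the trivial character. The $a_\chi$ are real, $\sum a_\chi^2=1$, and $J=N\sum a_\chi^2\chi$. Summing the last equation over $y$ gives
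\[
\frac{2\nu}{N}(1-a)=a^2-\sum_\chi a_\chi^3\ \le\ a^2(1-a)+(1-a^2)^{3/2}.
\]
Since $(1+a)\sqrt{1-a^2}\le\frac14(1+a)^2+1-a^2\le 2-a^2$, the right side is at most $2(1-a)$. But $\nu/N=\eps/\nu>1$. Hence $a=1$, and so $\theta=1$.
\end{proof}

\begin{prop}\label{prop:galois}
Each $E_\Lambda(x)$ is a unit of $k^{\rm ab}$, and $\sigma_rE_\Lambda(x)=E_{r^{-1}\Lambda}(r^{-1}x)$ for all $r\in\A^\times$.
\end{prop}

\begin{proof}
For $x\ne0$, equations \eqref{eq:refl} and \eqref{eq:limit} give $E(x)^2=\pm\eps^{-1}Q(x)X_\Lambda(x)$. By Lemma~\ref{lem:St}, $X_\Lambda(x)$ is an algebraic unit representing $\St_\eps(\one_{x+\Lambda})$. So $E(x)$ is an algebraic unit.

Let $\sigma\in\Gal(\Qb/k)$ restrict to $\sigma_r$. On $A_{r^{-1}\Lambda}$ put $E_1(y)=\sigma E_\Lambda(ry)$ and $E_2=E_{r^{-1}\Lambda}$. By Lemma~\ref{lem:St} again, the values of $E_1/E_2$ are roots of unity. Extending the forms $\omega$ to $\A$, we have
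\[
\omega_\Lambda(rx,ry)=rr'|r|\;\omega_{r^{-1}\Lambda}(x,y),
\]
and $\sigma$ acts on the roots of unity by the inverse of $rr'|r|\in\hat\Z^\times$. Hence $\sigma Q_\Lambda(ry)=Q_{r^{-1}\Lambda}(y)$, and likewise for the pairings. Since $\sigma$ fixes $\eps$, the function $E_1$ satisfies \eqref{eq:refl} and \eqref{eq:pent} on $A_{r^{-1}\Lambda}$. Lemma~\ref{lem:rigid} gives $E_1=E_2$. The case $r=1$ shows that the values lie in $k^{\rm ab}$.
\end{proof}

Take $\Lambda=\ff$, $\eps=\eps_\ff$ and $r\in\hat\cO_k^\times$ with $r\equiv1\pmod\ff$. We find that $E_\ff(\pm1)$ are units of $K_\ff$. By \eqref{eq:limit}, $X_\ff(1)$ is a real unit of $K_\ff$, and it represents $4\eta_{K_\ff,S_\ff}$. Together with \eqref{eq:norms}, this proves Proposition~\ref{prop:basic}(ii).

\section{Interpolation on a Finite Flat Group Scheme}\label{sec:scheme}

In this section and the next we assume that $\eps\equiv1\pmod{p^2}$. We fix $\Lambda$ and $j$, and regard $\Qb$ as a subfield of $\C_p$ by means of $j$. Let $\fp$ be the resulting prime of $k$, and let $\pi$ be a uniformiser of $k_\fp$, also viewed as an id\`ele. Put $m={\rm ord}_\fp(\nu)={\rm ord}_{\fp'}(\nu)\ge2$. Let $W\subset\C_p$ be the ring of integers in the completed maximal unramified extension of $k_\fp$, and $\bar W$ its integral closure in $\C_p$.

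\subsection{The Ring $\cR$}

Let $\cF$ be the Lubin--Tate group with $[\pi](T)=\pi T+T^{N\fp}$. Identify its torsion points with $k_\fp/\Lambda_\fp$ by any $\cO_{k_\fp}$-linear isomorphism. Then
\[
A=B\oplus C,
\]
where $C=\cF[\pi^m]$ is the $\fp$-primary part and $B$ is the sum of the other primary parts.

Let $\cR$ be the ring of functions $f$ on $A$ such that, for each $a\in B$, the function $z\mapsto f(a+z)$ on $C$ is given by a series in $W[[T]]$. So $\cR=\prod_BW[[T]]/([\pi^m](T))$ is the affine algebra of the group scheme $B\times\cF[\pi^m]$. We view $\Rb=\cR\otimes_W\bar W$ as a ring of functions on $A$, and $\cR\otimes_W\cR$ as a ring of functions on $A^2$.

\begin{lemma}\label{lem:R}
\textup{(i)} The function $\ang{x,y}$ lies in $\cR\otimes_W\cR$. The Fourier transform maps $\cR$ onto $\cR$, and hence $\Rb$ onto $\Rb$.

\textup{(ii)} A $W$-valued function supported on $B$ lies in $\cR$ if and only if its values are divisible by $\nu$. The same holds for $\bar W$ and $\Rb$.
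\end{lemma}

\begin{proof}
(i) Let $\cH$ be the $p$-divisible group of $\cF$ over $W$. If $p$ splits, replace it by its product with the constant group $k_{\fp'}/\Lambda_{\fp'}$. In all cases the points of $\cH[p^l]$ are $p^{-l}\Lambda/\Lambda$.

An element of inertia restricting to $\sigma_r$, with $r\in\cO_{k_\fp}^\times$, acts on these points by $r^{-1}$ and on $\mu_{p^\infty}$ by $N_{k_\fp/\Q_p}(r)^{-1}$. So the compatible perfect pairings $\ee(p^l\omega_\Lambda(x,y))$ are Galois equivariant. By Tate's full faithfulness theorem \cite[Theorem~4]{Ta1}, they come from an isomorphism of $\cH$ with its dual. In particular they are regular functions on $\cH[p^l]^2$.

Take $l$ so large that $p^l/\nu\in\cO_k\otimes\Z_p$. For $x\in\cH[\nu]$ and $y\in\cH[p^l]$ we have $\ang{x,p^ly/\nu}=\ee(p^l\omega_\Lambda(x,y))$. Since $p^l/\nu:\cH[p^l]\to\cH[\nu]$ is faithfully flat, $\ang{\cdot,\cdot}$ is regular on $\cH[\nu]^2$. The prime-to-$p$ part of the pairing has values in $W$, so the first assertion follows.

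At points of $C$ we have $[\pi^m]'=\pi^m\log_\cF'$, and $\log_\cF'\in W[[T]]^\times$. Euler's trace formula for the monic polynomial $[\pi^m]$ now shows that $\sum_{x\in A}f(x)\in\nu W$ for all $f\in\cR$. So the Fourier transform preserves $\cR$. It is onto by the inversion formula.

(ii) The series vanishing on $C\setminus\{0\}$ are the multiples of $[\pi^m](T)/T$, whose constant term is $\pi^m$.
\end{proof}

\subsection{The Function $E$ is a Unit of $\cR$}

\begin{thm}\label{thm:unit}
The function $E$ lies in $\cR^\times$.
\end{thm}

The proof has two stages. Coleman's method \cite{Co1} deals with the points outside $B$. The norm relation at $\fp$ does not determine the values on $B$, and for these we use \eqref{eq:four} and \eqref{eq:pent}.

\begin{lemma}\label{lem:coleman}
There exists $g\in\cR^\times$ which agrees with $E$ outside $B$.
\end{lemma}

\begin{proof}
Fix $a\in B$. By Proposition~\ref{prop:galois}, the map $z\mapsto E(a+z)$ on $C$ commutes with inertia. So $E(a+z)\in W[z]^\times$. Choose $g_0\in W[[T]]^\times$ with $g_0(z)=E(a+z)$ for one generator $z$ of $C$, and hence for all generators.

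Let $\varphi$ be the local Artin symbol of $\pi$. It acts as Frobenius on $W$ and fixes the torsion points of $\cF$. Lemma~\ref{lem:dist} and Proposition~\ref{prop:galois} give
\begin{equation}\label{eq:colemanrel}
\prod_{t\in\cF[\pi]}E(a+z+t)=\mu\,\varphi\bigl(E(a+\pi z)\bigr).
\end{equation}
Here $\mu\in W$. Pairing $t$ with $-t$ and using \eqref{eq:refl} shows that $\mu$ is a power of $\eps$ times a $p$-power root of unity. So $\mu\equiv1\pmod\pi$.

Let $\mathcal N$ be Coleman's operator, defined by $(\mathcal Nf)([\pi](T))=\prod_{t\in\cF[\pi]}f(T+_\cF t)$. It satisfies $\mathcal Nf\equiv\varphi f\pmod\pi$, and $\mathcal Nf\equiv1\pmod{\pi^{i+1}}$ whenever $f\equiv1\pmod{\pi^i}$ with $i\ge1$ (see \cite{Co1} or \cite[I.2.1]{dS}). Put $g_{i+1}=\varphi^{-1}(\mu^{-1}\mathcal Ng_i)$. Then $g_i\equiv g_{i-1}\pmod{\pi^i}$. By \eqref{eq:colemanrel} and induction, $g_i(z)=E(a+z)$ for $z$ of exact order $\pi^{m-i}$, when $0\le i<m$.

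The polynomial $[\pi^m]/[\pi^{m-i}]$ equals $\pi^i$ on $\cF[\pi^{m-i}]$ and vanishes on the rest of $C$. Hence the series
\[
g_0+\sum_{i=1}^{m-1}\frac{g_i-g_{i-1}}{\pi^i}\cdot\frac{[\pi^m]}{[\pi^{m-i}]}\ \in W[[T]]
\]
takes the value $E(a+z)$ at every non-zero $z\in C$. It is a unit because these values are.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unit}]
Take $g$ as in Lemma~\ref{lem:coleman} and put $\rho=E^\vee-g^{-1}$. This is a $W$-valued function supported on $B$. It suffices to show that its values are divisible by $\nu$. The same then holds for $E-g$, and Lemma~\ref{lem:R}(ii) applies.

\medskip\noindent\emph{Suppose that $p$ does not split in $k$.} Then $B$ is orthogonal to $C$, so $\hat\rho$ is constant on the cosets of $C$. Its values lie in $\bar W$, by \eqref{eq:four} and Lemma~\ref{lem:R}(i). So $\hat\rho\in\Rb$. Hence $\rho\in\Rb$, as required.

\medskip\noindent\emph{Suppose that $p$ splits in $k$.} Let $z$ generate $C$, and let $t\in B$ generate the $\fp'$-primary part of $A$. Then $t$ is orthogonal to $B$, we have $Q(z)=Q(t)=1$, and $\zeta=\ang{z,t}$ has order $p^m$. Moreover $W[z]=W[\zeta]$. Define operators
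\[
(\sM f)(x)=\ang{x,t}f(x),\qquad(\sS f)(x)=f(x+t).
\]
They commute, they preserve $\Rb$, and $\widehat{\sS f}=\sM^{-1}\hat f$.

Since $(\sM-1)E=(\sM-1)g$ lies in $\Rb$, equation \eqref{eq:four} gives $(\sS-1)E^\vee\in\Rb$. So $(\sS-1)\rho\in\Rb$, that is,
\begin{equation}\label{eq:rho}
\rho(a\pm t)\equiv\rho(a)\pmod\nu\qquad(a\in B).
\end{equation}

Now fix $a\in B$, and put $y=z-a$ and $f(x)=E(x+y)E^\vee(x)$. The function $\ang{\cdot,t}$ equals $1$ on $B$ and $\zeta^{-1}$ on $B-y$. By \eqref{eq:pent}, $\hat f$ agrees with an element of $\Rb$ outside these two cosets. So $(\sM-1)(\sM-\zeta^{-1})\hat f\in\Rb$, which means that
\[
\bigl(\sS-(1+\zeta)+\zeta\sS^{-1}\bigr)f\in\Rb .
\]
On the other hand,
\[
(\sM-\zeta^{-1})f\equiv(1-\zeta^{-1})\,E(\cdot+y)\,\rho\pmod{\Rb}.
\]
Apply $\sS-(1+\zeta)+\zeta\sS^{-1}$ to this congruence. The right side becomes an element of $\Rb$ supported on $B$. Evaluating it at $a$, and using Lemma~\ref{lem:R}(ii) and \eqref{eq:rho}, we obtain
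\begin{equation}\label{eq:rhoR}
(\zeta-1)\rho(a)R\equiv0\pmod{p^m},\qquad\text{where }\ R=\frac{E(z+t)+\zeta E(z-t)}{E(z)}-(1+\zeta).
\end{equation}

We claim that $(\zeta-1)^3$ does not divide $R$ in $W[\zeta]$. Let $\iota$ be the automorphism of $W[\zeta]$ over $W$ inverting $\zeta$. It is induced by $\sigma_r$ for $r=-1\in\cO_{k_\fp}^\times$. Put $\alpha=E(z+t)/E(z)$. By Proposition~\ref{prop:galois} and \eqref{eq:refl},
\[
\iota\alpha=\frac{E(t-z)}{E(-z)}=\frac{E(z)}{\zeta E(z-t)},\qquad\text{so that}\qquad R+1+\zeta=\alpha+\frac1{\iota\alpha}.
\]
Suppose that $(\zeta-1)^3$ divides $R$. Multiply the last equation by its conjugate under $\iota$ and subtract $4$. With $\vartheta=\alpha\cdot\iota\alpha$ we get
\[
(\vartheta-1)^2/\vartheta\equiv(\zeta-1)^2/\zeta\pmod{(\zeta-1)^3}.
\]
So $\vartheta-1$ is a uniformiser of $W[\zeta]$. This is impossible, since it is fixed by $\iota$ and $W[\zeta]$ is totally ramified over $W$. The claim follows.

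Equation \eqref{eq:rhoR} now gives $(\zeta-1)^3\rho(a)\equiv0\pmod{p^m}$. Since $m\ge2$, the valuation of $(\zeta-1)^3$ is less than that of $p$. As $\rho(a)$ lies in $W$, which has uniformiser $p$, we conclude that $p^m$ divides $\rho(a)$.
\end{proof}

\section{Differentiating the Pentagon Relation}\label{sec:diff}

Let $\partial=\log_\cF'(T)^{-1}\,d/dT$ be the invariant derivation of $\cF$. Since $\pi^m$ divides $\partial[\pi^m]$, it induces derivations of $\cR/\nu\cR$ and $\Rb/\nu\Rb$ which commute with translations. Expansion at the origin gives a ring homomorphism
\[
\cR\longrightarrow(W/\nu W)[Y]/(Y^2).
\]
To \emph{differentiate in $y$} an element of $\cR\otimes_W\cR$ will mean to apply this map in the variable $y$ and take the coefficient of $Y$. For instance, $f(x+y)$ yields $\partial f$.

Let $h\in\cR/\nu\cR$ be the result of differentiating $\ang{x,y}$ in $y$. The transform of $f(\cdot+y)$ is $\ang{\cdot,y}^{-1}\hat f$. Differentiating this identity gives
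\begin{equation}\label{eq:hat}
\widehat{\partial f}=-h\hat f\qquad\text{in }\Rb/\nu\Rb .
\end{equation}
By Theorem~\ref{thm:unit} we may put $\delta=\partial E/E\in\cR/\nu\cR$. We write $T\in\cR$ for the coordinate function on each coset of $C$. It vanishes on $B$.

\begin{prop}\label{prop:selfdual}
We have $T^2(\hat\delta+\delta)=0$ in $\cR/\nu\cR$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:unit} and Lemma~\ref{lem:R}, the function
\[
D(y,v)=\frac1\nu\sum_xE(x+y)E^\vee(x)\ang{x,v}-\frac{E(y)E(v)}{E(y+v)}
\]
lies in $\cR\otimes_W\cR$. By \eqref{eq:pent} it vanishes unless $y+v=0$. Thus $T(v)T(y+v)D(y,v)=0$ and $T(v)D(0,v)=0$. Differentiating the first of these equations in $y$ and using the second, we see that $T^2$ kills the derivative of $D$.

It remains to compute that derivative. The first term of $D$ gives the Fourier transform of $\partial E\cdot E^\vee=\delta+\delta(0)\,(\nu\one_0)$, which is $\hat\delta+\delta(0)$. The second gives $\delta(0)-\delta$. The difference is $\hat\delta+\delta$.
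\end{proof}

We now pass to the module $\Omega$ of K\"ahler differentials of $\bar W$ over $W$. Put $\mathrm L=\log_pE$, a function on $A$.

\begin{prop}\label{prop:dlog}
Let $x\in A$, and suppose that its $p$-primary component generates the $p$-primary part of $A$ over $\cO_k$. Then $p^2\hat{\mathrm L}(x)$ lies in $\bar W$, and
\[
2p^2\dlog E(x)=\bigl(p^2\hat{\mathrm L}(x)\bigr)\dlog\ang{x,x}\qquad\text{in }\Omega .
\]
\end{prop}

\begin{proof}
We have $\ang{t,\alpha x}=\ang{\alpha't,x}$ for $\alpha\in\cO_k$. So there is $t\in\cF[\pi]$ for which $\zeta=\ang{-t,x}$ is a primitive $p$th root of unity.

If $f\in W[[T]]^\times$, then $f(T+_\cF t)/f(T)$ lies in $1+tW[t][[T]]$. The $p$-adic valuation of $t$ is at least $1/(p^2-1)$, and $p^i/(p^2-1)-i>-1$ for all $i\ge0$. So $p$ times the logarithm of this quotient has integral coefficients. Applying this to the series representing $E$, we find that
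\[
\mathrm L_t=p\,\bigl(\mathrm L(\cdot+t)-\mathrm L\bigr)\in\Rb,\qquad\partial\mathrm L_t=p\,\bigl(\delta(\cdot+t)-\delta\bigr).
\]
Take Fourier transforms and evaluate at $x$. The first statement shows that $p(\zeta-1)\hat{\mathrm L}(x)\in\bar W$. The second, with \eqref{eq:hat}, gives
\[
-h(x)\cdot p(\zeta-1)\hat{\mathrm L}(x)\equiv p(\zeta-1)\hat\delta(x)\pmod\nu .
\]
Both $\zeta-1$ and $T(x)^2$ divide $p$, the latter because $x\notin B$. Proposition~\ref{prop:selfdual} therefore yields
\begin{equation}\label{eq:pointwise}
p^2\delta(x)\equiv h(x)\cdot p^2\hat{\mathrm L}(x)\pmod\nu .
\end{equation}

Let $\varpi=\log'_\cF(T(x))\,dT(x)\in\Omega$. Differentiating $[\pi^m](T(x))=0$ shows that $\nu\varpi=0$. The chain rule gives $\dlog E(x)=\delta(x)\varpi$. Since the pairing is bilinear and symmetric, it also gives $\dlog\ang{x,x}=2h(x)\varpi$. Now multiply \eqref{eq:pointwise} by $2\varpi$.
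\end{proof}

\begin{rem}
The even part of this formula can be checked directly, which tests the sign. By \eqref{eq:refl} we have $2\dlog(E(x)E(-x))=\dlog\ang{x,x}$. The same equation gives $\hat{\mathrm L}(x)+\hat{\mathrm L}(-x)=\nu^{-1}\log_p\eps$, and this is indeed congruent to $1$ modulo $\nu$. The reciprocity law comes from the odd part.
\end{rem}

\section{Proofs of the Main Results}\label{sec:proofs}

We use the following theorem of Sen \cite{Se}, see also \cite[\S8.1]{Vo}. Let $F/\Q_p$ be a finite extension containing $\zeta_l$, with uniformiser $\Pi$, and let $x\in\cO_F^\times$. Write $x=g_1(\Pi)$ and $\zeta_l=g_2(\Pi)$, where the $g_i$ are polynomials over the integers of the maximal unramified subfield of $F$. Put $a_i=g_i'(\Pi)/g_i(\Pi)$. Then
\begin{equation}\label{eq:sen}
[x,u]_{F,l}\equiv\frac1{p^l}\Tr_{F/\Q_p}\Bigl(\frac{a_1}{a_2}\log_pu\Bigr)\pmod{p^l}
\end{equation}
for all $u\in F$ such that $u-1$ has $p$-adic valuation greater than $2/(p-1)$. The order of the arguments varies in the literature. For our convention it is fixed by the case $x=\zeta_l$, since $\sigma_u$ acts on $\mu_{p^\infty}$ by $N_{F/\Q_p}(u)^{-1}$.

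Call an ideal $\ff$ \emph{saturated} if $p^2$ divides $\ff$ and $(\eps_\ff-1)\ff^{-1}$ is prime to $p$. For such $\ff$ take $\eps$, $\nu$ and $\Delta$ as in Theorem~\ref{thm:explicit}. On $A_\ff$ we have
\[
\ang{1,1}=\ee(\varrho),\qquad\text{where }\ \varrho=\frac{\nu'-\nu}{\Delta}=-(1+\eps^{-1})\frac\nu\Delta\in\Q .
\]
Let $p^l$ be the $p$-part of the denominator of $\varrho$. Then $l$ is the $p$-adic valuation of $\nu\sqrt{d_k}$. So locally at $p$ we have $\nu\mid p^l\mid p\nu$. Also $\zeta_l\in K_\ff$, because $\ang{1,1}=(\eps E_\ff(1)E_\ff(-1))^2$.

\begin{prop}\label{prop:approx}
Let $\ff$ be saturated, $L=K_\ff$ and $S=S_\ff$. For all $u\in U^1(L_p)$ with $u\equiv1\pmod{p^2}$,
\[
[\eta_{L,S},u]_{L,l}\equiv\Tr_{L_p/\Q_p}(\beta_{L,S}\log_pu)\pmod{p^{l-4}\Z_p}.
\]
\end{prop}

\begin{proof}
We work at one place above $p$, given by an embedding $j$ which we omit from the notation. Let $F$ be the closure of $L$. Put $X=X_\ff(1)$, and let $\Sigma=4\beta_{L,S}\in F$.

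We have $\ang{1,y}=\ee(-\Tr(\nu y/\Delta))$. Hence \eqref{eq:bexplicit} and \eqref{eq:limit} give
\[
\Sigma=-\frac\nu\Delta\bigl(\hat{\mathrm L}(1)-\hat{\mathrm L}(-1)\bigr).
\]
Since $\ff$ is saturated, Proposition~\ref{prop:dlog} applies to $x=\pm1$. It shows first that $p^{l+2}\Sigma\in\cO_F$. Next subtract the two identities it provides, and use $\dlog\ee(\varrho)=(p^l\varrho)\dlog\zeta_l$. This gives
\[
p^2\dlog X=\tfrac12(1+\eps^{-1})\,\bigl(p^{l+2}\Sigma\bigr)\dlog\zeta_l .
\]
Now $\frac12(1+\eps^{-1})\equiv1\pmod\nu$, and $p\nu$ kills $\dlog\zeta_l$. So, with $a_1$ and $a_2$ as in \eqref{eq:sen} for $x=X$,
\begin{equation}\label{eq:omega}
p^3(a_1-p^l\Sigma a_2)\,d\Pi=0\qquad\text{in }\Omega .
\end{equation}

For a finite extension of complete discretely valued fields of characteristic zero with perfect residue field, the module of differentials of the rings of integers is cyclic, with annihilator the different $\fD$. By transitivity of differents and a count of lengths, this module injects, after extension of scalars, into that of any larger extension of the same base.

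We use this twice. First, the annihilator of $d\Pi$ in $\Omega$ is generated by $\fD_{F/k_\fp}$. Since $\fD_{k_\fp/\Q_p}$ divides $p$, equation \eqref{eq:omega} gives
\[
p^4(a_1-p^l\Sigma a_2)\in\fD_{F/\Q_p}.
\]
Secondly, the annihilator of $\dlog\zeta_l=a_2\,d\Pi$ in $\Omega_{\cO_F/\Z_p}$ is generated by $\fD_{\Q_p(\zeta_l)/\Q_p}$. Hence $a_2^{-1}\fD_{F/\Q_p}\subset p^{l-1}\cO_F$. Together these give
\[
\frac{a_1}{p^la_2}-\Sigma\in p^{-5}\cO_F .
\]

Finally, $\log_pu\in p^2\cO_F$, and $\Tr_{F/\Q_p}(\cO_F)$ is contained in the trace of $\Z_p[\zeta_l]$, which is $p^{l-1}\Z_p$. So \eqref{eq:sen} gives $[X,u]_{F,l}\equiv\Tr_{F/\Q_p}(\Sigma\log_pu)$ modulo $p^{l-4}\Z_p$. Divide by $4$ and sum over the places above $p$.
\end{proof}

The loss of precision in Proposition~\ref{prop:approx} does not depend on $\ff$. It therefore disappears when we descend from a sufficiently high level.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
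By Proposition~\ref{prop:beta}, $\fs_{K,S}$ is independent of $j$. Moreover it is enough to show, for each $u\in U^1(K_p)$, that
\[
\mathrm t(u)=\Tr_{K_p/\Q_p}(\beta_{K,S}\log_pu)
\]
lies in $\Z_p$, and that $\mathrm t(u)\equiv[\eta_{K,S},u]_{K,n}\pmod{p^n}$ if $K\supset\mu_{p^n}$. For the first assertion we may take $n=0$ in what follows.

Choose $a\ge0$ with $u^{p^a}\equiv1\pmod{p^2}$. Choose $\ff_0$ divisible by $p^{n+a+4}$, with $S_{\ff_0}=S$ and $K\subset K_{\ff_0}$. Let $\ff$ agree with $\ff_0$ away from $p$, and with $(\eps_{\ff_0}-1)$ at $p$. Then $\ff_0\mid\ff\mid\eps_{\ff_0}-1$, so $\eps_\ff=\eps_{\ff_0}$. Thus $\ff$ is saturated, $S_\ff=S$ and $l\ge n+a+4$.

Apply Proposition~\ref{prop:approx} to $u^{p^a}$, with $L=K_\ff$. Since $\Tr_{L/K}\beta_{L,S}=\beta_{K,S}$, we get
\[
\mathrm t(u)\equiv[\eta_{L,S},u]_{L,l}\pmod{p^{l-a-4}\Z_p}.
\]
So $\mathrm t(u)\in\Z_p$. If $K\supset\mu_{p^n}$, the right side is congruent to $[\eta_{K,S},u]_{K,n}$ modulo $p^n$, by \eqref{eq:norms} and \eqref{eq:proj}.
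\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
We saw after Proposition~\ref{prop:galois} that $X_\ff(1)$ lies in $K_\ff$ and represents $4\eta_{K_\ff,S_\ff}$. By \eqref{eq:bexplicit}, $\Sigma$ is the component in $F$ of $4\beta_{K_\ff,S_\ff}$. Apply the congruence for $\mathrm t(u)$ to a semilocal unit supported at the one place concerned.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fe}]
The elements $\fs_{K_n,S}(u_n)$ are compatible by \eqref{eq:norms}, and integral by Theorem~\ref{thm:main}(i). By Theorem~\ref{thm:main}(ii) and \eqref{eq:equiv},
\[
\fs_{K_n,S}(u_n)\equiv\sum_{g\in\Gal(K_n/k)}\kappa(g)\,[g^{-1}\eta_{K_n,S},u_n]_{K_n,n}\;g^{-1}\pmod{p^n}.
\]
By \eqref{eq:norms}, the given homomorphism sends the right side to $\sum_{g\in G}[g^{-1}\eta_{K,S},u_n]_{K_n,n}\,g$. Let $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zp}]
The $L$-functions of non-trivial characters do not vanish at $s=1$. So $\xi_{K,S}$ generates $e_2(\Qb\otimes\cO_K^\times)$ over $\Qb G$. Brumer's theorem \cite{Br} says that $\ell_j$ is injective. Applied to each character component of $b_{K,S}$, it shows that $\lambda_{2,p}(\xi_{K,S})$ is invertible in $e_2\Qb_pG$.

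The pair $(\lambda_{1,p},\lambda_{2,p})$ identifies $\Qb_p\otimes_{\Z_p}U^1(K_p)$ with $(\Qb_pG)^2$. So on the $e_2$-part of this space, $\fs_{K,S}$ maps onto $e_2\Qb_pG$ and its kernel is spanned by the global units. Class field theory gives the first assertion.

For an id\`ele $a$ of $K$ put
\[
\chi(a)=\lim_n\ \sum_w\tfrac14[x_{K_n,S},a]_{K_{n,w},n}\in\Z_p,
\]
where $w$ runs over the finite places of $K_n$. By the product formula, $\chi$ is a character of $\Gal(\tilde K/K)$. On $U^1(K_p)$ it equals $\mathrm t$, by Theorem~\ref{thm:main} for the fields $K_n$ and the trace relation of Proposition~\ref{prop:beta}. By the first assertion, its conjugates under $G$ therefore cut out exactly $\tilde K_2$.

By \eqref{eq:equiv}, the restriction of $-4\chi$ modulo $p^n$ to $\Gal(\Qb/K_n)$ is the Kummer character of
\[
\prod_{g\in\Gal(K_n/K)}(g^{-1}x_{K_n,S})^{\kappa(g)} .
\]
The second assertion follows.
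\end{proof}

\end{document}
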